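# The Green–Griffiths–Lang conjecture and canonical degrees of curves on irregular surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Green–Griffiths–Lang conjecture for every irregular surface of general type. We also prove that the canonical degree of a curve on such a surface is bounded linearly by its geometric genus. The new case is irregularity one. Both results hold for surfaces of log general type with a nonconstant unit, such as complements of reducible normal crossing plane curves of degree at least four. The main step is a Mordell-type finiteness theorem for holomorphic sections of a family of hyperbolic curves over a periodically punctured plane.

## 1. Introduction

Let $X$ be a smooth complex projective surface, $D$ a simple normal crossing divisor (possibly empty), and $V=X\setminus D$. Suppose that $V$ is of log general type, that is, $K_X+D$ is big. Two conjectures predict a proper algebraic subset $Z\subset V$ with the following properties.

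- **Green–Griffiths–Lang.** Every entire curve (nonconstant holomorphic map $\mathbb C\to V$) lies in $Z$.
- **Lang–Vojta.** The degree of an algebraic curve not contained in $Z$ is bounded linearly in terms of its Euler characteristic.

For $D=\emptyset$, the second is the inequality $K_X\cdot C\le A(2g_C-2)+B$ studied by Autissier, Chambert-Loir and Gasbarri [ACG]. They showed that $A$ cannot in general be smaller than $\dim X$. The basic question is whether any $A$ exists.

### Previous results

For projective surfaces with $c_1^2>c_2$, both conjectures follow from work of Bogomolov [Bo], McQuillan [M1] and Miyaoka [Mi]. McQuillan also reports degeneracy of entire curves when $13c_1^2>9c_2$; see [M2].

Both conjectures hold for projective varieties of maximal Albanese dimension, by Yamanoi [Ya], following [NWY] and [Lu]. Cadorel, Deng and Yamanoi [CDY] proved degeneracy of entire curves for maximal quasi-Albanese dimension, and when $\pi_1(V)$ has a big reductive representation. Fibrations over a hyperbolic curve are accessible through the Schwarz lemma and height inequalities.

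These results leave out general fibrations over an elliptic curve or over $\mathbb G_m$. To my knowledge, even the finiteness of elliptic curves was open for surfaces of irregularity one.

For complements of plane curves, three components suffice by [NWY] and [CZ]. For two components of degrees $d_1\le d_2$, Hou, Wang and Xie [HWX], improving [Ro], treat generic pairs with $d_1\ge3$, or $d_1=2$ and $d_2\ge5$, or $d_1=1$ and $d_2\ge8$.

### New results

Fix an ample divisor $H$ and a hermitian metric on $X$. Write $\mathbb D$ for the unit disc.

**Theorem 1.** *Let $V$ be of log general type. Suppose that it has a dominant morphism to a smooth curve other than $\mathbb P^1$ and $\mathbb A^1$. Then there are a proper algebraic subset $Z\subset V$ and a constant $A>0$ with the following properties.*

*(a) If $C$ is a smooth projective curve and $f:C\to X$ is nonconstant with $f(C)\not\subset Z\cup D$, then*
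$$\deg f^*H\le A\,\bigl(2g_C-2+\#f^{-1}(D)\bigr).$$

*(b) For holomorphic maps $f:\mathbb D\to V$ with $f(0)$ in a given compact subset of $V\setminus Z$, the derivative $\|f'(0)\|$ is uniformly bounded.*

*In particular, $V$ is Kobayashi hyperbolic modulo $Z$, and every entire curve lies in $Z$.*

Together with the earlier results, this gives the following.

**Corollary 2.** *Let $X$ be a smooth projective surface of general type with $h^0(\Omega^1_X)>0$. Then $X$ contains only finitely many curves of geometric genus at most one, and they contain all entire curves. There is a constant $A$ such that every other irreducible curve satisfies $K_X\cdot C\le A(2g_C-2)$.*

**Corollary 3.** *The Green–Griffiths–Lang conjecture holds for every surface of log general type whose fundamental group has a finite-dimensional complex representation with infinite image. In particular, it holds if $b_1(V)>0$.*

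**Corollary 4.** *Conclusions (a) and (b) hold for the complement of every reducible simple normal crossing curve of degree at least $4$ in $\mathbb P^2$. The complement of two very general plane curves of total degree at least $5$ is Kobayashi hyperbolic and hyperbolically embedded.*

The bound $5$ is optimal: consider a common tangent to two conics, or a flex tangent in the case of a line and a cubic.

The key step is the following theorem.

**Theorem 5.** *Let $B=\mathbb C/\Lambda$ be $\mathbb G_m$ or an elliptic curve. Let $S\subset B$ be a nonempty finite set, with preimage $\tilde S\subset\mathbb C$. A non-isotrivial family of hyperbolic curves over $B\setminus S$ has only finitely many holomorphic sections over $\mathbb C\setminus\tilde S$. Their images are algebraic.*

For example, a non-isotrivial curve of genus at least two over $\mathbb C(t)$ has only finitely many points over $\bigcup_n\mathbb C(t^{1/n})$.

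The constant $A$ obtained here is not effective, and the method does not apply to simply connected surfaces.

### Method

The logarithm of a suitable distance between two nearby sections is subharmonic, with a definite amount of Riesz mass per period. So two sections that stay close on a half-plane coincide, and compactness then gives finiteness (§§2–3). If Theorem 1 failed, a limit current of curves or discs would be supported on finitely many algebraic curves. This contradicts the bigness of $K_X+D$ (§§4–6).

Several ingredients have precedents. Imayoshi and Shiga [IS] used Bers' uniformization for the geometric Mordell conjecture. The passage from half-planes to finiteness is familiar from expansive dynamics [BL]. Section 5 and Step 3 of §6 are variants of parts of McQuillan's proof of the Bloch principle [M2]. We prove the versions we need.

We freely use the Schwarz lemma, Brody–Zalcman rescaling, and the Kobayashi–Kwack theorem: a holomorphic map from a punctured disc to a hyperbolically embedded space extends to the ambient compact space [Ko].

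## 2. Families of hyperbolic curves

Let $B^\circ$ be a hyperbolic algebraic curve. A *family of hyperbolic curves* is the complement $Y\setminus D$, where $\pi:Y\to B^\circ$ is a smooth projective family of connected curves of genus $g_0$, and $D\subset Y$ is finite étale of degree $m$ over $B^\circ$, with $2g_0-2+m>0$.

The family is *isotrivial* if all marked fibres are isomorphic to a single $(F,D_F)$. It then has monodromy in the finite group $\operatorname{Aut}(F,D_F)$ and becomes a product on a finite étale cover.

### Uniformization

Give $Y$ orbifold order $4$ along $D$. The fibres are hyperbolic orbifolds, since $2g_0-2+3m/4>0$. The family of pairs is differentiably trivial over the universal cover $\mathbb D$ of $B^\circ$. Hence the orbifold universal cover
$$\varpi:W\to Y=W/\Gamma$$
is a complex manifold, with a submersion $t:W\to\mathbb D$ whose fibres are discs. The map $\varpi$ is unramified outside $D$ and has the local form $(x,t)\mapsto(x^4,t)$ along $D$.

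The kernel $G$ of $\Gamma\to\pi_1(B^\circ)$ acts on each fibre as a cocompact Fuchsian group. Choose a torsion-free normal subgroup $G'\subset G$ of finite index. Then $Y'=W/G'\to\mathbb D$ is a smooth family of compact curves of genus at least two.

Give the fibres of $W$ their Poincaré metrics, normalized as $|d\zeta|/(1-|\zeta|^2)$. Write $|\xi|$ for the norm of a vertical vector and $d$ for the fibrewise distance. We apply two known theorems to $Y'$.

**(B) Bers [Be].** *For each $w\in W$ there is a holomorphic function $\zeta$ on $W$ with $|\zeta|<2$ that is injective on every fibre, maps the fibre through $w$ onto $\mathbb D$, and vanishes at $w$.*

This is the Bers fibre space based at that fibre, with quasiconformal maps normalized as $\zeta+O(1/\zeta)$ at infinity. In particular, $(t,\zeta)$ identifies $W$ with a bounded domain in $\mathbb C^2$.

**(W) Wolpert [Wo], Schumacher [Sc].** *The function $\log|\partial/\partial\zeta|$ is plurisubharmonic on $W$. It is strictly plurisubharmonic along each fibre where the Kodaira–Spencer map of $Y'$ is nonzero.*

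If this Kodaira–Spencer map vanishes identically, then $Y'$ is a product and $G/G'$ acts by constant automorphisms. In that case $(Y,D)$ is isotrivial.

Taking suprema over holomorphic maps $h:W\to\mathbb D$, define
$$\Psi(w,w')=\sup_h|h(w)-h(w')|,\qquad \|\xi\|_c=\sup_h|dh(\xi)|.$$
Both functions are continuous and $\Gamma$-invariant. The function $\log\Psi$ is plurisubharmonic, and $\Psi\le2$. By (B), $\Psi$ vanishes only on the diagonal. For vertical vectors and for points in a common fibre, (B) and the Schwarz lemma give
$$\tfrac12|\xi|\le\|\xi\|_c\le|\xi|,\qquad \Psi(w,w')\le d(w,w').\tag{1}$$
Cauchy's estimates give
$$\Psi(w,w')=|\zeta(w)-\zeta(w')|\,\bigl(\|\partial/\partial\zeta\|_c(w_0)+o(1)\bigr)\tag{2}$$
as $w,w'\to w_0$ with $t(w)=t(w')$, locally uniformly in $w_0$.

### Sections

Let $M\to B^\circ$ be a local biholomorphism from a connected Riemann surface. A *section over $M$* is a holomorphic lift $M\to Y$. Call it *clean* if its image is either disjoint from $D$ or contained in $D$.

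A clean section has local lifts to $W$. A lift is determined by its value at one point and can be continued along every path.

**Lemma 6.**

*(i) The clean sections over $M$ form a compact metrizable space under locally uniform convergence. If $f_n\to f$ and chosen lifts converge at one point, then their continuations along any path converge locally uniformly to a lift of $f$.*

*(ii) If $M\to B^\circ$ is finite étale, the image of a clean section lies in an algebraic curve.*

*Proof.* (i) Locally, clean sections lift to sections of the proper family $Y'$. These are equicontinuous, since rescaling would otherwise give an entire curve in a fibre of $Y'$. Limits are clean by Hurwitz's theorem. The assertion about lifts follows from the same equicontinuity and the uniqueness of lifts.

(ii) We may assume that the section avoids $D$. After replacing $M$ by a finite cover of a Zariski open subset, the marked family has a projective stable model $\bar Y\to\bar M$. By the Kobayashi–Kwack theorem, it suffices to show that the complement of the marked sections and of the fibres over $\bar M\setminus M$ is hyperbolically embedded in $\bar Y$.

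If it is not, some entire curve $h$ in $\bar Y$ is a limit of discs in this complement. Since $M$ is hyperbolic, $h$ lies in a fibre. Near a node, $\bar Y$ has equation $xy=t^k$, and neither $x$ nor $y$ vanishes on the approximating discs. If $h$ met the node, it would be constant by Hurwitz's theorem. For the same reason $h$ avoids the marked points. This is impossible, because a stable curve minus its nodes and marked points is hyperbolic. ∎

## 3. The finiteness theorem

Let $B=\mathbb C/\Lambda$, where $\Lambda$ is $\mathbb Z$ or a lattice, and let $p:\mathbb C\to B$ be the projection. Put $B^\circ=B\setminus S$ and $M=\mathbb C\setminus\tilde S$. The group $\Lambda$ acts by translation on sections over $M$.

We need some notation for isotrivial families. Put $k=\#\operatorname{Aut}(F,D_F)$. Near $s\in\tilde S$, the substitution $z=s+\tau^k$ trivializes the family. A clean section $f$ on a punctured neighbourhood of $s$ becomes a map $\hat f$ from a punctured $\tau$-disc to $F$. By Picard's theorem, $\hat f$ extends over $0$.

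If $f_n\to f$ on the punctured neighbourhood, then $\hat f_n\to\hat f$ uniformly near $0$. Indeed, by the Schwarz lemma, the area of $\hat f_n$ on $|\tau|<r$ tends to $0$ with $r$, uniformly in $n$. So rescaling at $0$ cannot produce a nonconstant limit.

**Theorem 7.** *Let $\mathcal S$ be a closed $\Lambda$-invariant set of clean sections over $M$. If the family is isotrivial, assume the following.*

*(†) For some $s\in\tilde S$, the set of values $\{\hat f(0):f\in\mathcal S\}$ is finite.*

*Then $\mathcal S$ is finite, and the images of its members lie in an algebraic curve.*

This contains Theorem 5.

*Proof.* If $\mathcal S$ is finite, each member is fixed by a subgroup of finite index in $\Lambda$, and Lemma 6(ii) applies. For finiteness it suffices to prove the following claim.

> Let $\mathcal R\subset\mathcal S$ be closed and invariant, and suppose that either all or none of its members lie in $D$. Then every member of $\mathcal R$ is isolated in $\mathcal S$.

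Indeed, apply this first to the sections lying in $D$. Their complement is then closed, so the claim applies to it too. Thus $\mathcal S$ is compact and discrete. Fix such an $\mathcal R$.

**Step 1: a subharmonic function attached to two close sections.**

Let $P$ be a closed fundamental parallelogram for $\Lambda$, or a closed vertical strip of width one if $\Lambda=\mathbb Z$. Choose it with boundary disjoint from $\tilde S$. We call the sets $P+\lambda$ *tiles*.

Remove from $P$ small open discs around the points of $\tilde S$. In the strip case, also remove the two ends $|\operatorname{Im}z|>h_0$, with $h_0$ large. This leaves a compact connected set $Q$, which is a deformation retract of $P\setminus\tilde S$.

For two points in a fibre of $Y$, let $d$ denote the least distance between their lifts to a common fibre of $W$. Put
$$\delta_\lambda(f,g)=\max_{z\in Q+\lambda}d(f(z),g(z)).$$
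This is continuous in $(f,g)$ and vanishes only if $f=g$. Call the tile $P+\lambda$ *$\varepsilon$-close* for $(f,g)$ if $\delta_\lambda(f,g)\le\varepsilon$.

The set $\{f(z):f\in\mathcal R,\ z\in Q+\Lambda\}$ is compact. It is either contained in $D$ or disjoint from $D$. By proper discontinuity, there is $\varepsilon_0>0$ such that distinct lifts of any one of its points to a common fibre of $W$ are more than $4\varepsilon_0$ apart.

Let $f\in\mathcal R$ and $g\in\mathcal S$, and suppose that $P+\lambda$ is $\varepsilon_0$-close. At each point of $Q+\lambda$ there is a pair of germs of lifts $(\tilde f,\tilde g)$ at distance less than $2\varepsilon_0$. This pair is unique modulo the diagonal action of $\Gamma$, and its distance is in fact at most $\varepsilon_0$. Continuation along paths in $Q+\lambda$ therefore preserves this class of pairs.

By the deformation retraction, continuation gives a well-defined pair modulo $\Gamma$ at every point of $(P+\lambda)\setminus\tilde S$. The pairs on two adjacent close tiles agree, since the intersection of the tiles is connected and meets $Q+\Lambda$.

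Thus
$$u_{f,g}=\log\Psi(\tilde f,\tilde g)\le\log2$$
is a single-valued subharmonic function on the interior of the union of the $\varepsilon_0$-close tiles. It extends across $\tilde S$ because it is bounded above. If $f\ne g$, it is not identically $-\infty$ on any open set.

**Step 2: a lower bound for the Riesz mass.**

*There are $\varepsilon\in(0,\varepsilon_0]$ and $R,c>0$ with the following property. If $f\in\mathcal R$, $g\in\mathcal S\setminus\{f\}$, and all tiles meeting $\{|z|<R\}$ are $\varepsilon$-close, then $\Delta u_{f,g}$ has mass at least $c$ on this disc.*

Suppose not. Take counterexamples $(f_n,g_n)$ for $\varepsilon=c=1/n$ and $R=n$, and write $u_n=u_{f_n,g_n}$. After passing to a subsequence, $f_n$ and $g_n$ converge to the same section $f$. By Lemma 6(i), near any point of $M$ the lifts defining $u_n$ can be chosen to converge to one lift $\tilde f$ of $f$.

*The non-isotrivial case.* By (2), locally on $M$,
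$$u_n=\log|\zeta\circ\tilde f_n-\zeta\circ\tilde g_n|+\log\|\partial/\partial\zeta\|_c\circ\tilde f+o(1)$$
uniformly. A zero of $\zeta\circ\tilde f_n-\zeta\circ\tilde g_n$ would give $\Delta u_n$ an atom of mass at least $2\pi$. So the first term is harmonic. Since $\Delta u_n\to0$, the second term is harmonic too.

Now consider
$$\beta=\log\frac{|\partial/\partial\zeta|}{\|\partial/\partial\zeta\|_c}\circ\tilde f.$$
The fraction is the ratio of two $\Gamma$-invariant norms on a line, so $\beta$ is a well-defined function on $M$. It is bounded by (1) and subharmonic by (W). It therefore extends to a bounded subharmonic function on $\mathbb C$, and so is constant. But (W) makes it strictly subharmonic wherever the Kodaira–Spencer map is nonzero. This is a contradiction.

*The isotrivial case.* Take $s$ as in (†). For large $n$ we have $\hat f_n(0)=\hat g_n(0)=\hat f(0)=:y$.

Choose a small orbifold disc about $y$, whose preimage in the orbifold universal cover of $F$ is a disjoint union of discs centred at the lifts of $y$. On a fixed small $\tau$-disc, both $\hat f_n$ and $\hat g_n$ take values in it. Their chosen lifts converge to the same limit, so for large $n$ they lie in the same component.

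For each such $n$, both lifts are within $O(|\tau|^{1/4})$ of the centre of this component. By (1),
$$u_n(z)\le\tfrac1{4k}\log|z-s|+O(1)\qquad(z\to s).$$
So $\Delta u_n$ has an atom of mass at least $2\pi/(4k)$ at $s$. This is again a contradiction.

**Step 3: sections close on a half-plane coincide.**

Let $v$ be a unit vector in the real span of $\Lambda$. Suppose that $f\in\mathcal R$ and $g\in\mathcal S$ satisfy $\delta_\lambda(f,g)\le\varepsilon$ whenever $\langle\lambda,v\rangle>0$. We show that $f=g$.

Suppose that $f\ne g$. The function $u=u_{f,g}$ is subharmonic and bounded above on a half-plane $\Omega=\{\langle z,v\rangle>C\}$. For a large fixed $L$, choose $\lambda_j\in\Lambda$ at bounded distance from $jLv$, for $j\ge1$. The discs of radius $R$ about the $\lambda_j$ are disjoint and lie in $\Omega$. By Step 2 and translation invariance, each carries Riesz mass at least $c$.

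Fix $z\in\Omega$. The Green function of $\Omega$ is
$$G_\Omega(z,z')=\tfrac12\log\Bigl(1+\frac{4\operatorname{dist}(z,\partial\Omega)\operatorname{dist}(z',\partial\Omega)}{|z-z'|^2}\Bigr).$$
It is at least $c_z/j$ on the $j$-th disc, for some $c_z>0$. The Riesz representation gives
$$u(z)\le\log2-\frac1{2\pi}\int G_\Omega(z,\cdot)\,\Delta u=-\infty.$$
This holds for all $z\in\Omega$, contrary to $f\ne g$.

**Step 4: isolation.**

Suppose that $g_n\to f\in\mathcal R$ with $g_n\in\mathcal S\setminus\{f\}$. By Step 3, some $\lambda$ satisfies $\delta_\lambda(f,g_n)>\varepsilon$. Let $\lambda_n$ be one of least modulus. Then $|\lambda_n|\to\infty$. Pass to a subsequence along which
$$f(\cdot+\lambda_n)\to f'\in\mathcal R,\qquad g_n(\cdot+\lambda_n)\to g'\in\mathcal S,\qquad -\lambda_n/|\lambda_n|\to v.$$
Then $\delta_0(f',g')\ge\varepsilon$, so $f'\ne g'$.

If $\langle\lambda,v\rangle>0$, then $|\lambda_n+\lambda|<|\lambda_n|$ for large $n$. Hence $\delta_\lambda(f',g')\le\varepsilon$. This contradicts Step 3. ∎

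## 4. A pointwise inequality

Let $V$ be as in Theorem 1. After blowing up points of $D$ and taking the Stein factorization, we have a morphism $\pi:X\to\bar B$ with connected fibres. It maps $V$ into an open subset $B\subset\bar B$ with $\chi(B)\le0$. Write $F_b$ for the fibre over $b$.

Since $K_X+D$ is big, it has positive degree on a general fibre. So there is a nonempty finite set $S\subset B$ such that $V$ is a family of hyperbolic curves over $B^\circ=B\setminus S$.

Suppose first that $\chi(B)=0$, and use the notation of §3. Let $\mathcal S_V$ be the set of locally uniform limits on $M$ of holomorphic maps
$$\sigma_n:\{|z|<R_n\}\to V,\qquad \pi\circ\sigma_n=p,\qquad R_n\to\infty.$$
It is a closed $\Lambda$-invariant set of clean sections.

**Lemma 8.** *The images of all members of $\mathcal S_V$ lie in a finite union of algebraic curves.*

*Proof.* By Theorem 7, we need only check (†) when the family is isotrivial. If the local monodromy at some $s$ is nontrivial, then $\hat f(0)$ is one of its finitely many fixed points.

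Otherwise the monodromy factors through $\pi_1(B)$. There is then a finite étale cover $B'\to B$ over which the trivialization defines a dominant rational map $\Phi:F\times B'\dashrightarrow X$. Choose a finite set $I\supset D_F$ such that $\Phi$ is regular on $(F\setminus I)\times B'$.

This product has log Kodaira dimension at most one, so $\Phi$ cannot map it into $V$. The preimage of $D$ in the product is therefore a nonempty divisor. It lies over $S$, so it contains $(F\setminus I)\times\{s'\}$ for some $s'$.

Let $s\in\tilde S$ lie over $s'$, and let $\sigma$ be a section with values in $V$ on a neighbourhood of $s$. Then $\hat\sigma(0)\in I$, since otherwise $\sigma(s)=\Phi(\hat\sigma(0),s')\in D$. This property passes to limits, which proves (†). ∎

Let $Z_0\subset X$ be the union of $D$, the fibres over $S$, and, if $\chi(B)=0$, the curves of Lemma 8. Fix a Kähler form $\omega$ on $X$.

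For a hyperbolic Riemann surface $\Sigma$, let $\mu_\Sigma$ be the area form of its complete metric of curvature $-1$, divided by $2\pi$. If $\Sigma$ is algebraic, its total mass is $-\chi(\Sigma)$. Put $\mu_\Sigma=0$ if $\Sigma$ is not hyperbolic.

For $f:\Sigma\to V$ and an effective divisor $J$ not containing its image, put
$$\mu(f,J)=\mu_{\Sigma\setminus f^{-1}(J)}.$$
For $b\in B$, the form $m_b=\mu_{B\setminus\{b\}}/(1-\chi(B))$ has mass one. By the Schwarz lemma,
$$\nu(f,b):=\mu(f,F_b)-(\pi f)^*m_b\ge0.$$

**Proposition 9.** *Let $x\in X\setminus Z_0$. There are points $b_1,b_2\in B$, outside any prescribed countable set, a neighbourhood $O$ of $x$, and a constant $C$ such that*
$$f^*\omega\le C\bigl(\nu(f,b_1)+\nu(f,b_2)\bigr)\quad\text{on }f^{-1}(O)$$
*for every nonconstant holomorphic $f:\Sigma\to V$ whose image is not contained in $Z_0\cup F_{b_1}\cup F_{b_2}$.*

*Proof.* The surfaces $\Sigma\setminus f^{-1}(F_{b_i})$ are hyperbolic. Indeed, they map nonconstantly either to $B\setminus\{b_i\}$ or to a hyperbolic fibre of $V$.

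For any $b\ne\pi(x)$, there are $O$ and $C$ such that
$$f^*\omega\le C\mu(f,F_b)\quad\text{on }f^{-1}(O).\tag{3}$$
To see this, let $h:\mathbb D\to V\setminus F_b$ have $h(0)$ near $x$. By the Schwarz lemma, $\pi h$ maps a disc of fixed radius into $B^\circ$. On that disc, $h$ lifts to the bounded domain $W$, with centre in a fixed compact set. Cauchy's estimate bounds $h'(0)$. Applying this to universal covering discs gives (3).

If $\chi(B)<0$, then $\nu(f,b)\ge\mu(f,F_b)/2$, and we are done.

Suppose that $\chi(B)=0$, and choose $z_0\in p^{-1}(\pi(x))$. Choose $b_1,b_2\ne\pi(x)$ so that no ray from $z_0$ meets both $p^{-1}(b_1)$ and $p^{-1}(b_2)$. For a given $b_1$, this excludes only a null set of $b_2$.

If the proposition fails for these points, then (3) gives maps $f_n:\Sigma_n\to V$ and points $a_n\in\Sigma_n$ such that
$$f_n(a_n)\to x,\qquad \frac{(\pi f_n)^*\mu_{B\setminus\{b_i\}}}{\mu(f_n,F_{b_i})}(a_n)\to1\quad(i=1,2).$$
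Lift $\pi f_n:\Sigma_n\setminus f_n^{-1}(F_{b_i})\to B\setminus\{b_i\}$ to the universal covers based at $a_n$ and $\pi(x)$. We get self-maps $\varphi_{n,i}$ of $\mathbb D$ with $\varphi_{n,i}(0)\to0$ and $|\varphi_{n,i}'(0)|\to1$. Along a subsequence they converge to rotations. They therefore have inverse branches on discs exhausting $\mathbb D$.

Let $\Omega_i$ be the plane with a slit removed from each point of $p^{-1}(b_i)$ to infinity, directed away from $z_0$. The sets $\Omega_i$ are open and star-shaped about $z_0$. By the choice of $b_1,b_2$, they cover $\mathbb C$. The map $p:\Omega_i\to B\setminus\{b_i\}$ lifts to $\mathbb D$, sending $z_0$ to $0$.

Given $R$, choose open sets $\Omega_i'\Subset\Omega_i$, star-shaped about $z_0$, that together cover $\{|z|\le R\}$. For large $n$, the inverse branches give maps
$$\psi_{n,i}:\Omega_i'\to\Sigma_n,\qquad \pi f_n\psi_{n,i}=p,\qquad \psi_{n,i}(z_n)=a_n.$$
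Here $z_n\to z_0$ lifts $\pi f_n(a_n)$. The two maps agree near $z_n$, and hence on the connected set $\Omega_1'\cap\Omega_2'$. They glue, and composing with $f_n$ gives a section of $V$ over $\{|z|<R\}$ with value $f_n(a_n)$ at $z_n$.

Let $R\to\infty$ and take a diagonal subsequence. By Lemma 6(i) we obtain a member of $\mathcal S_V$ with value $x$ at $z_0$. This contradicts $x\notin Z_0$. ∎

## 5. Limit currents

We now take $H$ very ample and $\omega$ a Fubini–Study form in its class.

**Lemma 10.** *Let $E$ be an effective divisor and put $U=V\setminus E$. Suppose that (a) or (b) of Theorem 1 fails for $Z=E\cap V$. Then there are*

- *nonconstant holomorphic maps $f_n:\Sigma_n\to V$ and weights $\gamma_n\ge0$ on $\Sigma_n$,*
- *a countable set $\mathcal N\subset U$ meeting every $f_n(\Sigma_n)$,*
- *a closed positive current $\Theta$ on $X$ with $\Theta(\omega)=1$,*

*such that $\int\gamma_nf_n^*\eta\to\Theta(\eta)$ for all smooth $(1,1)$-forms $\eta$. Moreover, every effective divisor $J$ disjoint from $\mathcal N$ satisfies*
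$$0\le\limsup_n\int\gamma_n\,\mu(f_n,J)\le\Theta\cdot J.\tag{4}$$

*Proof.* **Suppose that (a) fails.** There are nonconstant maps $f_n:C_n\to X$ meeting $U$, of degrees $d_n=\deg f_n^*H$, such that $\Sigma_n=f_n^{-1}(V)$ satisfies $-\chi(\Sigma_n)<d_n/n$.

Put $\gamma_n=1/d_n$, and let $\Theta$ be a subsequential limit of the normalized integration currents. Let $\mathcal N$ consist of one point of $U$ on each curve. Then (4) follows from Gauss–Bonnet:
$$\int\mu(f_n,J)\le d_n/n+\deg f_n^*J.$$

**Suppose that (b) fails.** There are maps $f_n:\mathbb D\to V$ with $f_n(0)\in U$ converging to a point of $U$ and with $\|f_n'(0)\|\to\infty$. Let $\mathcal N$ consist of these centres and their limit. Put
$$T_n(r)=\int\log^+\frac r{|z|}\,f_n^*\omega.$$
All implied constants below are independent of $n$.

*Choice of radii.* For $1/2\le r<1$, represent $f_n$ on $\{|z|<r\}$ by a holomorphic vector of homogeneous coordinates whose norm is one on the boundary. Its norm is at most one inside. By Jensen's formula, its norm at $0$ is $e^{-T_n(r)}$. Cauchy's estimate gives
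$$\|f_n'(z)\|\le Ce^{T_n(r)}\qquad\text{for }|z|\le e^{-T_n(r)}/8.\tag{5}$$
In particular, $T_n(1/2)\to\infty$.

For large $n$ there is $r_n\in[1/2,3/4]$ such that
$$T_n(r_n+2\delta_n)\le2T_n,\qquad\text{where }T_n:=T_n(r_n),\quad\delta_n:=T_n^{-1/2}.\tag{6}$$
Otherwise, iterate $r\mapsto r+2T_n(r)^{-1/2}$ starting from $1/2$. The value $T_n(r)$ at least doubles at each step, while $r$ stays below $3/4$. This is impossible.

Put $\gamma_n=T_n^{-1}\log^+(r_n/|z|)$, and let $\Theta$ be a subsequential limit of the resulting positive currents of mass one.

*Closedness.* For a smooth one-form $\alpha$, Stokes' theorem gives
$$\Bigl|\int\gamma_nf_n^*d\alpha\Bigr|\le\frac{C_\alpha}{T_n}\int_{|z|<r_n}\frac{\|f_n'\|}{|z|}\,dx\,dy.$$
By (5), the disc $|z|\le e^{-T_n}/8$ contributes $O(1)$ to the last integral. On the remaining annulus, put $\ell=\log((r_n+\delta_n)/|z|)$. There,
$$\int\|f_n'\|^2\ell\,dx\,dy=O(T_n),\qquad \int\frac{dx\,dy}{|z|^2\ell}=O(\log T_n).$$
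By Cauchy–Schwarz, the annulus contributes $O(\sqrt{T_n\log T_n})$. Hence $\Theta$ is closed.

*Proof of (4).* Let $A_n=f_n^{-1}(J)$ as a set, and let $\theta_J$ be a smooth Chern form of $J$. The centres $f_n(0)$ stay away from $J$. So the Poincaré–Lelong and Jensen formulas give, for every $r<1$,
$$\sum_{a\in A_n}\log^+\frac r{|a|}\le\int\log^+\frac r{|z|}\,f_n^*\theta_J+O(1).\tag{7}$$
By (6) and (7), the set $A_n'=A_n\cap\{|z|\le r_n+\delta_n\}$ has $O(T_n^{3/2})$ points.

Let $\varrho_n|dz|$ be the complete metric of curvature $-1$ on $\mathbb D\setminus A_n$. As distributions on $\mathbb D$,
$$\Delta\log\varrho_n=\varrho_n^2-2\pi\sum_{a\in A_n}[a],$$
where $[a]$ is the Dirac mass. Also $\varrho_n(0)\ge2$. Jensen's formula therefore gives
$$T_n\int\gamma_n\,\mu(f_n,J)\le\sum_{a\in A_n}\log^+\frac{r_n}{|a|}+\int_0^{2\pi}\log\varrho_n(r_ne^{i\theta})\,\frac{d\theta}{2\pi}.\tag{8}$$
For $|z|=r_n$, comparison with a disc about $z$ gives
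$$\varrho_n(z)^{1/2}\le\sqrt2\Bigl(\delta_n^{-1/2}+\sum_{a\in A_n'}|z-a|^{-1/2}\Bigr).$$
The circular mean of the right side is $O(T_n^{3/2})$. By concavity of the logarithm, the last term of (8) is $O(\log T_n)$. Now (4) follows from (7) and (8) on dividing by $T_n$. ∎

## 6. Proof of Theorem 1

**Step 1: choice of the exceptional set.**

We may blow up $X$ and replace $D$ by its reduced preimage. The open surface remains of log general type, and conclusions (a) and (b) descend to the original surface. Proposition 9 remains valid at points outside the preimage of $Z_0$ and the exceptional curves.

Write $K_X+D$ as the sum of an ample and an effective $\mathbb Q$-divisor. After blowing up, we obtain a simple normal crossing divisor $D'=D+E$ that contains the preimage of $Z_0$ and all exceptional curves, and for which
$$K_X+D\sim_{\mathbb Q}H'+N,\qquad H'\text{ ample},\quad N\ge0,\quad \operatorname{Supp}N\subset D'.\tag{9}$$

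Choose a finite morphism $X\to\mathbb P^2$, and add to $E$ the preimages of five general lines. By Bertini's theorem, $D'$ still has simple normal crossings. The complement of five general lines is hyperbolically embedded in $\mathbb P^2$ [Gr]. Rescaling and finiteness of the morphism show that maps from $\mathbb D$ to $U=X\setminus D'$ form a normal family of maps to $X$.

Let $D_i$ be the components of $D'$, and let $D_i^\circ$ be $D_i$ minus the other components. Each $D_i^\circ$ has at least four punctures, so it is hyperbolic. By adjunction,
$$\int\mu_{D_i^\circ}=(K_X+D')\cdot D_i.\tag{10}$$

We claim that Theorem 1 holds with $Z=E\cap V$. Suppose not, and take $f_n,\gamma_n,\mathcal N,\Theta$ from Lemma 10.

**Step 2: $\Theta$ is supported on $D'$.**

Let $b\in B\setminus\pi(\mathcal N)$. Let $\eta$ be a smooth form with compact support in $B\setminus\{b\}$ and $0\le\eta\le m_b$. Since $\Theta$ is closed,
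$$\Theta(\pi^*\eta)=\Bigl(\int\eta\Bigr)\,\Theta\cdot F_b.$$
Letting $\eta$ increase to $m_b$ gives
$$\liminf_n\int\gamma_n(\pi f_n)^*m_b\ge\Theta\cdot F_b.$$
Together with (4) for $J=F_b$, this shows that $\int\gamma_n\,\nu(f_n,b)\to0$.

By Proposition 9, $\Theta$ vanishes near every point of $U$. The support theorem for closed positive currents gives
$$\Theta=\sum_i a_i[D_i],\qquad a_i\ge0.$$

**Step 3: a lower bound for hyperbolic area.**

Let $\eta$ be a smooth real $(1,1)$-form on $X$ that vanishes near the singular points of $D'$ and satisfies $\eta|_{D_i^\circ}\le\mu_{D_i^\circ}$ for all $i$. Let $\varepsilon>0$. We claim that $D'$ has a neighbourhood $O$ such that
$$h^*\eta\le(1+\varepsilon)\mu_{\mathbb D}\quad\text{at }0$$
for every holomorphic $h:\mathbb D\to U$ with $h(0)\in O$.

Otherwise, normality gives a limit $h:\mathbb D\to X$ of discs in $U$, with $h(0)\in D'$ and $h^*\eta\ge(1+\varepsilon)\mu_{\mathbb D}$ at $0$. Then $h(0)$ lies in some $D_i^\circ$. By Hurwitz's theorem, $h(\mathbb D)$ lies in $D_i$ and avoids the other components. Thus $h^*\eta\le h^*\mu_{D_i^\circ}\le\mu_{\mathbb D}$, a contradiction.

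Choose a cutoff function $0\le\psi\le1$ supported in $O$ and equal to one on $D'$. Apply the claim to universal covering discs of $\Sigma_n\setminus f_n^{-1}(E)$. This gives
$$f_n^*(\psi\eta)\le(1+\varepsilon)\,\mu(f_n,E).$$
Integrating against $\gamma_n$ and using (4), we obtain
$$\sum_i a_i\int_{D_i}\eta\le(1+\varepsilon)\,\Theta\cdot E.$$
Now let $\varepsilon\to0$, and let the restrictions of $\eta$ increase to the forms $\mu_{D_i^\circ}$. By (10),
$$\Theta\cdot(K_X+D+E)\le\Theta\cdot E.$$

Hence $\Theta\cdot(K_X+D)\le0$. On the other hand, $\Theta\cdot H'>0$, and (4) gives $\Theta\cdot N\ge0$. This contradicts (9), and proves (a) and (b).

Hyperbolicity modulo $Z$ follows from (b) by integrating the Kobayashi–Royden metric. Finally, let $f$ be an entire curve. Applying (b) to $z\mapsto f(z_0+Rz)$ with $R\to\infty$ shows that $f'(z_0)=0$ whenever $f(z_0)\notin Z$. So $f$ lies in $Z$. ∎

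## 7. Proofs of the corollaries

**Corollary 2.** If the Albanese image of $X$ is a curve, it has genus at least one, and Theorem 1 applies. Otherwise $X$ has maximal Albanese dimension, and [Ya] applies.

In both cases there is a proper algebraic subset that contains all entire curves, and outside which the degree is bounded linearly by the genus. Curves of geometric genus at most one are exactly those containing an entire curve, so they lie in this subset. Enlarging $A$ accounts for its finitely many components of genus at least two. ∎

**Corollary 3.** The conclusion descends along finite étale covers and proper birational morphisms.

Suppose first that $b_1(V)>0$. If $h^0(\Omega_X^1)=0$, the components of $D$ satisfy a nontrivial relation in $\operatorname{Pic}X$. This gives a nonconstant morphism $V\to\mathbb G_m$, and Theorem 1 applies. It also applies if the Albanese image of $X$ is a curve. In the remaining case, $V$ maps generically finitely to an abelian variety, and the conclusion is proved in [CDY].

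In general, pass to a finite étale cover so that the Zariski closure of the image of the representation is connected. If this group is solvable, its abelianization has positive dimension, so $b_1(V)>0$.

Otherwise it has a nontrivial semisimple quotient. By [CDY, Corollary B], after a further finite étale cover and birational modification, $V$ has a dominant morphism to a positive-dimensional variety whose entire curves all lie in a proper algebraic subset. If that variety is a surface, the conclusion follows directly. If it is a curve, it is hyperbolic, and Theorem 1 applies. ∎

**Corollary 4.** Let $P_1,P_2$ be equations of two components, of degrees $d_1,d_2$. Then $P_1^{d_2}/P_2^{d_1}$ is a nonconstant unit on $V$. The divisor $K_{\mathbb P^2}+D$ is ample when $\deg D\ge4$, so Theorem 1 applies.

For a very general pair of total degree $d$, Chen [Ch] proved that the normalization $f:C\to\mathbb P^2$ of any irreducible curve not contained in $D$ satisfies
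$$2g_C-2+\#f^{-1}(D)\ge(d-4)\deg f.$$
If $d\ge5$, every algebraic curve in $V$ is therefore hyperbolic. By Theorem 1, $V$ contains no entire curve.

Each component of $D$ meets the other in $d_1d_2\ge4$ points, so the boundary strata contain no entire curves either. Green's criterion [Gr] states that these two conditions imply hyperbolicity and hyperbolic embedding. ∎
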